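\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Quantum Loop Algebras as Twists of Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\g$ be a simple complex Lie algebra, $\sigma$ an automorphism of its Dynkin diagram, and $q\in\C^\times$ not a root of unity. We prove that, on finite-dimensional modules, the quantum loop algebra $U_q(L^\sigma\g)$ with its Drinfeld--Jimbo coproduct is a quantum twist of the Yangian $Y(\g)$. That is, its finite-dimensional modules form a tensor category equivalent to an explicit tensor subcategory of Yangian modules. For $\sigma=\mathrm{id}$ this was conjectured by Gautam and Toledano Laredo. It follows that the tensor category of finite-dimensional $U_q(L^\sigma\g)$-modules depends neither on $q$ nor on $\sigma$.
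\end{abstract}

\section{Introduction}

Let $\g$ be a simple complex Lie algebra. By the theorem of A.~Belavin and V.~Drinfeld \cite{BD}, a nondegenerate $\g\otimes\g$-valued solution of the classical Yang--Baxter equation
\begin{equation}
[X^{12}(u),X^{13}(u+v)]+[X^{12}(u),X^{23}(v)]+[X^{13}(u+v),X^{23}(v)]=0
\end{equation}
is rational, trigonometric or elliptic. The basic rational solution is quantized by the Yangian $Y=Y(\g)$. The basic trigonometric solutions are attached to automorphisms $\sigma$ of the Dynkin diagram, and they are quantized by the quantum loop algebras $U=U_q(L^\sigma\g)$.

S.~Khoroshkin, I.~Pop, M.~Samsonov, A.~Stolin and V.~Tolstoy \cite{KPSST} studied the resulting Lie bialgebra structures on $\g[u]$ by sorting them into twisting classes. Rational solutions lie in one class and quasi-trigonometric solutions in another. The first class is quantized by twists of $Y$, the second by twists of a Hopf subalgebra $U_q(\g[u])$ of the untwisted $U$. The two classes have different classical doubles, so no polynomial twist joins them. In \cite{KPSST} one passes from the second to the first by a degeneration $q\to1$, which is carried out for particular twists of $\mathfrak{sl}(2)$ and $\mathfrak{sl}(3)$.

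We show that the rational and the trigonometric quantum groups do differ by a twist, once the twist is only required to act in finite-dimensional modules. No limit is taken: $q$ is any nonzero complex number which is not a root of unity. For a suitable set $\Pi\subset\C$ of spectral parameters we construct an equivalence of tensor categories
\begin{equation}\label{intro}
\Rep_\Pi Y(\g)\ \simeq\ \Rep U_q(L^\sigma\g),
\end{equation}
where both sides carry their standard coproducts (Theorem \ref{main}). We deduce that the right-hand side is independent of $q$ and of $\sigma$ (Corollary \ref{indep}).

A relation between the two algebras was first stated by Drinfeld \cite{D1}. For $\sigma=\mathrm{id}$, S.~Gautam and V.~Toledano Laredo found an isomorphism of their formal completions as algebras \cite{GT1}, and then the equivalence \eqref{intro} of abelian categories \cite{GT2}. In \cite{GT3} they made this equivalence compatible with the deformed Drinfeld tensor products, which are defined only for generic spectral parameters. They conjectured that it is also compatible with the standard tensor products. To our knowledge this conjecture has remained open. On each side the two products are related by a unitriangular factor of the $R$-matrix; see \cite{KT,EKP} for $U$, \cite{GTW} for $Y$, and also \cite{H2,Zh}. These factors have poles, and the difficulty is to prove that the poles cancel for all modules, including the non-semisimple ones.

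For $\sigma\ne\mathrm{id}$, D.~Hernandez \cite{H1} identified the Grothendieck rings of the twisted and the untwisted algebras. The two categories were compared through quiver Hecke algebras in \cite{KKKO}. The results of R.~Fujita \cite{Fu} and K.~Naoi \cite{Na} give equivalences between the subcategories attached to a Dynkin quiver. Our equivalence applies to the whole category.

In Sections 2 and 3 we recall the functor of \cite{GT2} and extend it to $\sigma\neq\mathrm{id}$. In Sections 4 and 5 we construct the twist for modules in general position. For $\sigma=\mathrm{id}$ this reassembles the ingredients just mentioned. The cancellation of poles is proved in two steps. For tensor products of fundamental modules we show in Section 6 that poles can occur only in codimension two, hence not at all. In Section 7 we expand the twist around the rational degeneration $q=1$. The absence of poles then becomes a family of identities in $Y\otimes Y$, which can be tested on the modules of Section 6. Analytic continuation brings us back to the given $q$. Section 8 completes the proof, and Section 9 illustrates it for $\mathfrak{sl}(2)$.

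\section{Yangians and quantum loop algebras}

Let $\alpha_i$, $i\in I$, be the simple roots of $\g$. Put $b_{ij}=(\alpha_i,\alpha_j)$, where short roots have square length $2$. Thus $b_{ij}\in\Z$ and $|b_{ij}|\le6$. Let $\sigma$ have order $r\in\{1,2,3\}$. We take $\tau\in\C\setminus\Q$ and set
\[
\omega=e^{2\pi\ii/r},\qquad e(u)=e^{2\pi\ii\tau u},\qquad q=e(1),\qquad q^{1/2}=e(1/2).
\]
We use the realizations of \cite{D2}.

The Yangian $Y$ is generated by elements $x^\pm_{i,n}$, $n\geq0$, and the pairwise commuting coefficients of the series $\xi_i(u)=1+2\sum_{n\ge0}\xi_{i,n}u^{-n-1}$. For a polynomial $f=\sum f_nv^n$ write $x^\pm_i[f]=\sum f_nx^\pm_{i,n}$. The relations are
\begin{gather}
\xi_i(u)\,x_j^\pm[f]\,\xi_i(u)^{-1}=x_j^\pm\Big[\Big(\frac{u-v+b_{ij}}{u-v-b_{ij}}\Big)^{\pm1}f(v)\Big],\label{Y1}\\
[x^+_{i,m},x^-_{j,n}]=\delta_{ij}\,\xi_{i,m+n},\label{Y2}
\end{gather}
together with quadratic and Serre relations. Each of the latter involves only the $x^+$ or only the $x^-$, and we shall not need their form.

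The quantum loop algebra $U$ is generated by elements $X^\pm_{i,n}$, $n\in\Z$, and the pairwise commuting coefficients of the series $\Psi^\pm_i(z)=\sum_{n\ge0}\Psi^\pm_{i,\pm n}z^{\mp n}$, where $\Psi^\pm_{i,0}=K_i^{\pm1}$. Define $X^\pm_i[f]$ for Laurent polynomials $f(w)$ as above. The relations are
\begin{gather}
\Psi^\epsilon_{\sigma i}(z)=\Psi^\epsilon_i(\omega^{-1}z),\qquad X^\pm_{\sigma i}[f(w)]=X^\pm_i[f(\omega w)],\label{U0}\\
\Psi^\epsilon_i(z)\,X_j^\pm[f]\,\Psi^\epsilon_i(z)^{-1}=X_j^\pm\Big[\prod_{k=0}^{r-1}\Big(\frac{q^{b_{\sigma^ki,j}}\omega^kz-w}{\omega^kz-q^{b_{\sigma^ki,j}}w}\Big)^{\pm1}f(w)\Big],\label{U1}\\
[X^+_{i,m},X^-_{j,n}]=\sum_{0\le k<r,\ \sigma^ki=j}\omega^{kn}\big(\Psi^+_{i,m+n}-\Psi^-_{i,m+n}\big),\label{U2}
\end{gather}
where $\epsilon=\pm$, together with relations involving only the $X^+$ or only the $X^-$. We have absorbed the usual constant of \eqref{U2} into $X^+_i$. Up to scalars, the $X^\pm_{i,0}$ are Chevalley generators. Together with the $\Psi^\pm_i$ they generate $U$.

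All modules are finite-dimensional. All $U$-modules are of type 1, that is, the $K_i$ are diagonalizable with eigenvalues in $q^\Z$. They form the category $\Rep U$.

Each algebra $A=Y,U$ is graded by $\deg x^\pm=\deg X^\pm=\pm1$ and $\deg\xi=\deg\Psi=0$. Put $(A\otimes A)_+=\sum_{n>0}A_{-n}\otimes A_n$. Let $A^0$ be the subalgebra generated by the coefficients of the $\xi_i$ or $\Psi^\pm_i$, and $A^\pm$ the subalgebra generated by the $x^\pm$ or $X^\pm$. We use the following known facts.

\medskip
\textbf{(F1)} \cite{Le,Be,Da3}. The multiplication map $A^-\otimes A^0\otimes A^+\to A$ is bijective. The only relations in $A^0$ are commutativity and, for $U$, the relations $K_iK_i^{-1}=1$ and \eqref{U0}. If $Y$ is filtered by the second index of its generators, then $\operatorname{gr}Y=U(\g[u])$ as a Hopf algebra.

\textbf{(F2)} \cite{Kn,Da1,Da2}. The standard coproducts satisfy
\begin{gather*}
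\Delta x^\pm_{i,0}=x^\pm_{i,0}\otimes1+1\otimes x^\pm_{i,0},\\
\Delta X^+_{i,0}=X^+_{i,0}\otimes1+K_i\otimes X^+_{i,0},\qquad
\Delta X^-_{i,0}=X^-_{i,0}\otimes K_i^{-1}+1\otimes X^-_{i,0},\\
\Delta\xi_i(u)\equiv\xi_i(u)\otimes\xi_i(u),\qquad
\Delta\Psi^+_i(z)\equiv\Psi^+_i(z)\otimes\Psi^+_i(z)\pmod{(A\otimes A)_+}.
\end{gather*}

\textbf{(F3)} \cite{D2,Be,Da3}. The formulas relating the above generators of $U$ to the Chevalley generators are uniform in $q$. Their coefficients are rational functions of $q^{1/2}$ with poles only at zero and at roots of unity. The same is therefore true of the coproduct of each generator, written in terms of the generators.

\textbf{(F4)} \cite{CP1,CP2,H1}. Call a joint eigenvalue of the $\xi_i(u)$, or of the $\Psi_i^+(z)$, a \emph{loop weight}. Simple modules are classified by their highest loop weights, and these are exactly the products of \emph{fundamental} loop weights. For $Y$ the latter are indexed by $(j,a)\in I\times\C$, and for $U$ by $(j,c)\in I\times\C^\times$ modulo $(j,c)\sim(\sigma j,\omega c)$. Their $i$-th components are, respectively,
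\[
\Big(\frac{u-a+b_{jj}}{u-a}\Big)^{\delta_{ij}},\qquad
\prod_{0\le k<r,\ \sigma^ki=j}q^{b_{jj}/2}\,\frac{\omega^kz-q^{-b_{jj}}c}{\omega^kz-c}.
\]

\textbf{(F5)} \cite{AK}, \cite[\S9]{Ka}. Let $q$ be transcendental, and let $N$ be a fundamental $U$-module with highest vector $v$. Let $N_c$ be its pull-back by the automorphism $X^\pm_{i,n}\mapsto c^nX^\pm_{i,n}$. There is a finite set $E\subset\C^\times$ with $E\cap E^{-1}=\emptyset$ and the following properties. If $c_l/c_k\notin E$ for all $k<l$, then $v^{\otimes n}$ generates $N_{c_1}\otimes\dots\otimes N_{c_n}$. If $c_k/c_l\notin E$ for all $k<l$, then $v^{\otimes n}$ lies in every nonzero submodule of this product.

\medskip
We next recall how the currents act in a module (cf.\ \cite{GT2}). By \eqref{Y1} there is $T_i\in Y^0$ with $[T_i,x^\pm_{i,n}]=\pm x^\pm_{i,n+1}$. Hence
\begin{equation}\label{rat}
x_i^\pm(u):=\sum_{n\geq0}x^\pm_{i,n}u^{-n-1}=(u\mp\ad T_i)^{-1}x^\pm_{i,0},\qquad \xi_i(u)=1+2[x_i^+(u),x^-_{i,0}]
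\end{equation}
act as rational functions. Thus $x^\pm_i[f]=\Res f(u)x_i^\pm(u)\,du$, where $\Res$ is the sum of the residues at the finite poles. This makes sense for every \emph{germ} $f$ on a set containing the poles, by which we mean a choice of a holomorphic germ at each point of the set. Only finitely many Taylor coefficients of $f$ are involved, so relations extend from polynomials to germs by interpolation.

Similarly, in a $U$-module the kernel of $f\mapsto X^\pm_i[f]$ has finite codimension and is stable under multiplication by $w^{\pm r}$, by \eqref{U1}. So $X^\pm_i[f]$ depends only on a finite jet of $f$ on a finite subset of $\C^\times$. By \eqref{U2}, the series $\Psi_i^\pm$ are then the expansions of one rational function $\Psi_i(z)$. The relations \eqref{Y2} and \eqref{U2} become
\begin{align}
[x_i^+[f],x_j^-[h]]&=\tfrac12\delta_{ij}\Res f(u)h(u)\xi_i(u)\,du,\label{Y3}\\
[X_i^+[f],X_j^-[h]]&=\sum_{\sigma^ki=j}\Res f(z)h(\omega^kz)\Psi_i(z)\,\frac{dz}z,\label{U3}
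\end{align}
where the last residues are taken over $\C^\times$.

\begin{remark}\label{shift}
Suppose that the germ $f$ is zero except at one point $a$. Then $x_j^\pm[f]$ maps each generalized loop weight space into another one, and it multiplies the loop weight by the value at $v=a$ of the factor in \eqref{Y1}. Indeed, this value is the only eigenvalue of conjugation by $\xi_i(u)$ on the space of such operators. The same holds for $X^\pm_j[f]$ and \eqref{U1}.
\end{remark}

For a $Y$-module $V$, let $S(V)$ be the finite set of numbers $a+n$, where $a$ is a zero or a pole of a loop weight of $V$, $n\in\Z$ and $|n|\le6$. By Remark \ref{shift} and \eqref{rat}, it contains all poles of $x_i^\pm(u)$ and $\xi_i(u)^{\pm1}$. By (F2), $S(V\otimes W)\subset S(V)\cup S(W)$. Hence, if $\Pi=\Pi+\Z$, the modules with $S(V)\subset\Pi$ form a tensor category. We denote it by $\Rep_\Pi Y$.

Let $V(s)$ be the pull-back of $V$ by the Hopf automorphism which replaces $u$ by $u-s$ in all currents.

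\begin{lemma}\label{fam}
On $V_1(s_1)\otimes\dots\otimes V_n(s_n)$ the currents $x_i^\pm(u)$ and $\xi_i(u)^{\pm1}$ are holomorphic in $(u,s_1,\dots,s_n)$ outside the hyperplanes $u-s_k\in S(V_k)$.
\end{lemma}
\begin{proof}
Elements of $Y$ act polynomially in $s=(s_1,\dots,s_n)$. By \eqref{rat}, the entries of $x_i^\pm(u)$ and $\xi_i(u)$ are rational in $(u,s)$, with denominators monic in $u$. For each $s$ their poles lie on the given hyperplanes, so the reduced denominators vanish nowhere else. The determinant of $\xi_i(u)$ is a product of components of loop weights, which gives the claim for $\xi_i(u)^{-1}$.
\end{proof}

Finally we introduce the commuting operators
\[
D_i[f]=\Res f(u)\,\xi_i(u)^{-1}\xi_i'(u)\,du .
\]
For polynomial $f$ they are given by elements of $Y^0$. On a generalized loop weight space, $\xi_i(u)$ is a scalar rational function times the exponential of a nilpotent rational function $\nu(u)$. There $D_i[f]=\sum_an_af(a)-\Res f'\nu\,du$, where $\sum n_a a$ is the divisor of the scalar function. In particular $\exp D_i[\log f]$ does not depend on the branches of the logarithm. We have
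\begin{equation}\label{D1}
D_i[1]=0,\qquad D_i[u]=-2\xi_{i,0},\qquad \exp D_i[\log(w-u)]=\xi_i(w).
\end{equation}
The relation \eqref{Y1} is equivalent to
\begin{equation}\label{D2}
[D_i[f],x_j^\pm[h]]=\pm x_j^\pm[h\,\nabla_{ij}f],\qquad(\nabla_{ij}f)(x)=f(x-b_{ij})-f(x+b_{ij}).
\end{equation}

\section{From rational to trigonometric modules}

\begin{definition}
A set $\Pi=\Pi+\Z\subset\C$ is \emph{admissible} if $r\tau(a-b)\notin\Z$ for all distinct $a,b\in\Pi$. Then $e$ is injective on $\Pi$, and the $r$ sets $\omega^ke(\Pi)$ are disjoint. We call $\Pi$ \emph{complete} if, moreover, these sets cover $\C^\times$.
\end{definition}

Since $\tau\notin\Q$, the set $\Z$ is admissible, and every admissible set lies in a complete one. For admissible $\Pi$, choose branches of
\[
\gamma_k(x)=-\log\frac{\Gamma(k/r+\tau x)}{\Gamma(k/r)}\qquad(1\le k\le r)
\]
at the points of $\Pi-\Pi$, and put $\gamma_{ij}=\sum_{1\le k\le r,\ \sigma^ki=j}\gamma_k$. Since $b_{\sigma i,\sigma j}=b_{ij}$, we have
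\begin{equation}\label{N}
\sum_l\nabla_{il}\gamma_{lj}=\sum_l\nabla_{lj}\gamma_{il}=:N_{ij}.
\end{equation}
On $V\in\Rep_\Pi Y$ we define invertible operator-valued germs on $\Pi$ by
\[
g_i^+(w)=\exp\sum_jD_j[\gamma_{ij}(w-u)],\qquad g_i^-(w)=\exp\sum_jD_j[\gamma_{ji}(u-w)].
\]
Let $y_i^\pm[f]=\Res f(w)g_i^\pm(w)x_i^\pm(w)\,dw$, and set
\begin{align}
\Psi_i(z)&=\prod_{k=0}^{r-1}q^{\xi_{\sigma^ki,0}}\exp D_{\sigma^ki}\Big[\log\Big(1-\frac{e(u)}{\omega^kz}\Big)\Big],\label{G1}\\
X_i^\pm[f]&=c_i^\pm\sum_{k=0}^{r-1}y^\pm_{\sigma^ki}\big[f(\omega^{-k}e(w))\big],\qquad c_i^+=4\pi\ii\tau\, e^{N_{ii}(0)},\quad c_i^-=1.\label{G2}
\end{align}

For $r=1$ these are the formulas of \cite{GT2} up to normalization, and the next theorem is proved there. We give a proof for all $r$.

\begin{theorem}\label{abelian}
Formulas \eqref{G1} and \eqref{G2} define a $U$-module $GV$ on the space $V$. The functor $G$ is an isomorphism of $\Rep_\Pi Y$ onto the category of $U$-modules whose loop weights have all zeros and poles in $\bigcup_k\omega^ke(\Pi)$. If $\Pi$ is complete, this category is $\Rep U$.
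\end{theorem}
\begin{proof}
The function $\Psi_i(z)$ is rational, and $\Psi_i(\infty)=\Psi_i(0)^{-1}=\prod_kq^{\xi_{\sigma^ki,0}}$. Relation \eqref{U0} is clear, and \eqref{U1} follows from \eqref{D2}. By \eqref{D1}, the $k$-th factor of $\Psi_i(e(w))$ equals $\exp D_{\sigma^ki}[\log\sin\pi(\tau(w-u)+k/r)]$. The reflection formula for $\Gamma$ therefore gives, near $\Pi$,
\begin{equation}\label{fact}
\Psi_i(e(w))=g_i^+(w)\,\xi_i(w)\,g_i^-(w).
\end{equation}
In the two products of $y_i^+[f]$ and $y_j^-[h]$, move the factors $g^\pm$ to the left. By \eqref{D2} and \eqref{N}, this produces the factor $e^{-N_{ij}(w-v)}$ in both. Hence, by \eqref{Y3} and \eqref{fact},
\begin{align}
[y_i^+[f],y_j^-[h]]&=\Res_w\Res_v f(w)h(v)e^{-N_{ij}(w-v)}g_i^+(w)g_j^-(v)\,[x_i^+(w),x_j^-(v)]\,dv\,dw\notag\\
&=\tfrac12\delta_{ij}\,e^{-N_{ii}(0)}\Res f(w)h(w)\Psi_i(e(w))\,dw.\label{cross}
\end{align}
Since $dz/z=2\pi\ii\tau\,dw$, this is \eqref{U3} for germs supported on $e(\Pi)$. The general case follows from \eqref{U0}. The remaining relations of $U$ hold automatically, by Proposition \ref{auto} of the Appendix.

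By \eqref{fact}, the loop weights of $V$ and $GV$ have corresponding divisors on $\Pi$ and $e(\Pi)$. So it is enough to invert $G$ for complete $\Pi$. Let $M$ be a $U$-module. By (F4) and Remark \ref{shift}, each of its loop weights is obtained by the scalar version of \eqref{G1} from rational functions which equal $1$ at infinity and have divisors on $\Pi$. Define
\[
D_i[f]=\sum_{a\in\Pi}\Res_{u=a}f(u)\,\Psi_i(e(u))^{-1}d\Psi_i(e(u)),\qquad\xi_i(w)=\exp D_i[\log(w-u)].
\]
Then $D_i[1]=0$, and $\xi_i$ is rational with $\xi_i(\infty)=1$.

We check that \eqref{G1} holds. By \eqref{U0}, the logarithmic differentials of its two sides have the same principal parts on $\C^\times$, and they are regular at $0$ and $\infty$. So the ratio of the two sides is constant. Its square is $1$, because both sides satisfy $\Psi_i(0)\Psi_i(\infty)=1$. It is unipotent by the description of the loop weights. Hence it equals $1$, and \eqref{fact} holds as well.

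Now define $y_i^\pm$ by applying \eqref{G2} to germs supported on $e(\Pi)$, and define $x_i^\pm$ by multiplying $y_i^\pm$ by $(g_i^\pm)^{-1}$ under the residue sign. Relation \eqref{U1} gives \eqref{D2}, hence \eqref{Y1}. The computation \eqref{cross}, with $g^\pm$ replaced by their inverses, gives \eqref{Y3}. By Proposition \ref{auto} we obtain a module in $\Rep_\Pi Y$. The two constructions are mutually inverse, and both preserve morphisms.
\end{proof}

We can now state our main result.

\begin{theorem}\label{main}
Let $\tau\in\C\setminus\Q$ and let $\Pi$ be admissible. There are natural isomorphisms of $U$-modules
\[
F_{V,W}:GV\otimes GW\longrightarrow G(V\otimes W)\qquad(V,W\in\Rep_\Pi Y),
\]
equal to the identity when $V$ or $W$ is the trivial module, such that
\begin{equation}\label{cocycle}
F_{V_1\otimes V_2,V_3}\,(F_{V_1,V_2}\otimes1)=F_{V_1,V_2\otimes V_3}\,(1\otimes F_{V_2,V_3}).
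\end{equation}
All tensor products are taken with the standard coproducts. In particular, for complete $\Pi$ the tensor categories $\Rep_\Pi Y$ and $\Rep U$ are equivalent.
\end{theorem}

\begin{remark}
Complete each algebra to the algebra of endomorphisms of the forgetful functor on the category in question. Then $G$ identifies the two completions. Theorem \ref{main} says that $\mathcal F=F^{-1}$ is a quantum twist of the completed Yangian, and that $\Delta_U=\mathcal F\Delta_Y\mathcal F^{-1}$.
\end{remark}

\section{Cartan part of the twist}

The construction of this section is a local version of the abelian twist of \cite{GT3}.

\begin{definition}
A \emph{kernel} on a set $T\subset\C$ is a matrix $(\varphi_{ij})$ of germs on $T+\{-6,\dots,6\}$ such that, on $T$ and for some branches of the $\gamma_k$,
\begin{equation}\label{kernel}
\sum_l\nabla_{il}\varphi_{lj}=\sum_l\nabla_{lj}\varphi_{il}=\gamma_{ij}.
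\end{equation}
\end{definition}

\begin{lemma}\label{exist}
If $\Pi$ is admissible, there is a kernel on $\Pi-\Pi$.
\end{lemma}
\begin{proof}
The entries of $\nabla=(\nabla_{ij})$ are Laurent polynomials in the unit shift $\mathsf s$. Its determinant is nonzero, since $\nabla_{ij}\equiv-2b_{ij}(\mathsf s-1)$ modulo $(\mathsf s-1)^2$. The scalar equations $(\det\nabla)\psi_k=\gamma_k$ can thus be solved by recursion along each coset of $\Z$. Put $\psi_{ij}=\sum_{\sigma^ki=j}\psi_k$, and let $\varphi$ be the result of applying the adjugate matrix of $\nabla$ to $(\psi_{ij})$. Both equations \eqref{kernel} hold, because $\nabla$ commutes with $\sigma$.
\end{proof}

Given a kernel on $S(V)-S(W)$, we define an operator on $V\otimes W$ by
\begin{equation}\label{J}
J_{V,W}=\exp\Theta,\qquad\Theta=\sum_{i,j}(D_i\otimes D_j)[\varphi_{ij}(u-v)].
\end{equation}
Here $u$ refers to $V$ and $v$ to $W$. The operator $J=J_{V,W}$ commutes with $Y^0\otimes Y^0$.

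\begin{lemma}\label{conj}
We have
\begin{align*}
J(x_i^\pm[f]\otimes1)J^{-1}&=\Res f(w)\,x_i^\pm(w)\otimes g_i^+(w)^{\pm1}\,dw,\\
J(1\otimes x_i^\pm[f])J^{-1}&=\Res f(w)\,g_i^-(w)^{\mp1}\otimes x_i^\pm(w)\,dw.
\end{align*}
Hence a change of kernel multiplies $J$ by an operator commuting with $Y\otimes Y$. If $\varphi$ solves \eqref{kernel} with zero right-hand side, then $\Theta$ commutes with $Y\otimes Y$.
\end{lemma}
\begin{proof}
Consider the operators $\Res x_i^\pm(w)\otimes h(w)\,dw$, where the germ $h$ takes values in the image of $Y^0$. By \eqref{D2}, $\ad\Theta$ multiplies $h$ by
\[
\pm\sum_{l,j}D_j[(\nabla_{il}\varphi_{lj})(w-v)]=\pm\sum_jD_j[\gamma_{ij}(w-v)].
\]
Exponentiating gives the first formula. The second is obtained in the same way from the other equation in \eqref{kernel}. The sign changes because $\nabla$ now acts on the variable $v$ in $\varphi(u-v)$. The same computation proves the last assertion.
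\end{proof}

\section{The twist for modules in general position}

Choose numbers $\lambda_i$ with $\sum_i\lambda_ib_{ij}=1$ for all $j$. They are $\sigma$-invariant. We grade every $Y$-module by the eigenvalues of $\rho=\sum\lambda_i\xi_{i,0}$. This is compatible with the gradings of $Y$ and $U$, and on $GV$ the degree is determined by the eigenvalues of the $K_i$.

We call the subspaces $V\otimes W_n$ of $V\otimes W$ its \emph{blocks}. For an operator $C$ on $V\otimes W$, let $C_n$ be the component which raises the degree in $W$ by $n$. We say that $C$ is \emph{triangular} if it preserves the total degree and $C_n=0$ for $n<0$. Then $C_0$ is its \emph{diagonal part}.

Put $M'=GV\otimes GW$ and $M''=G(V\otimes W)$. By (F2), $D_i[f]$ is triangular on $V\otimes W$, with diagonal part $D_i[f]\otimes1+1\otimes D_i[f]$. Hence $\Psi_i(z)$ is triangular on both $M'$ and $M''$, with diagonal part $\Psi_i(z)\otimes\Psi_i(z)$.

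\begin{definition}
Modules $V\in\Rep_{\Pi_1}Y$ and $W\in\Rep_{\Pi_2}Y$ are \emph{in general position} if $\Pi_1$ and $\Pi_2$ can be chosen disjoint, with admissible union. They are \emph{separated} if $S(V)\cap S(W)=\emptyset$ and $r\tau(a-b)\notin\Z$ for all distinct $a,b\in S(V)\cup S(W)$.
\end{definition}

Modules in general position are separated. For separated modules, a joint eigenvalue of the $\Psi_i\otimes\Psi_i$ determines, through its divisor, the Yangian loop weights of both factors. It therefore determines their degrees. So there is a linear combination $H$ of coefficients of the $\Psi^+_i$ whose diagonal part $H_0$ has disjoint spectra on different blocks. We say that such an $H$ \emph{separates}. In this case $\ad H_0$ is invertible on the operators of the form $C_n$ with $n\neq0$.

\begin{proposition}\label{generic}
Let $V,W$ be in general position. There is a unique operator $F_{V,W}:M'\to M''$ which commutes with all $\Psi_i(z)$ and has diagonal part $J_{V,W}$. It is triangular, natural in $V$ and $W$, and an isomorphism of $U$-modules. For three modules pairwise in general position, with a common kernel, \eqref{cocycle} holds.
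\end{proposition}
\begin{proof}
Let $H$ separate, and let $H',H''$ be its actions on $M',M''$. Solving degree by degree, we find triangular $R',R''$ with diagonal part $1$ such that $H'R'=R'H_0$ and $H''R''=R''H_0$. The operator $R'^{-1}\Psi_i(z)R'$ commutes with $H_0$. So it preserves the blocks and equals $\Psi_i(z)\otimes\Psi_i(z)$. The same holds for $R''$. Consequently the operators $M'\to M''$ commuting with all $\Psi_i$ are exactly
\begin{equation}\label{RCR}
R''CR'^{-1},\qquad\text{where $C$ commutes with all }\Psi_i(z)\otimes\Psi_i(z).
\end{equation}
Such an operator is triangular with diagonal part $C$. This proves existence and uniqueness. Naturality follows as well: after passing to direct sums it suffices to consider endomorphisms of $V$ and $W$, and these commute with $J$.

We now show that $F_{V,W}$ is $U$-linear. Pull back the module structure of $M'$ by $R'$, and that of $M''$ by $R''J$. We must prove that the two resulting structures on $V\otimes W$ coincide. In both of them
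\begin{equation}\label{lead}
\Psi_i=\Psi_i\otimes\Psi_i,\qquad(X^+_{i,0})_0=X^+_{i,0}\otimes1,\qquad(X^-_{i,0})_{-1}=1\otimes X^-_{i,0}.
\end{equation}
For $M'$ this follows from (F2), since conjugation by $R'$ does not change the lowest component of an operator. For $M''$, it follows from \eqref{rat} and (F2) that the lowest components of $x_j^+(w)$ and $x_j^-(w)$ on $V\otimes W$ are $x_j^+(w)\otimes1$ and $1\otimes x^-_j(w)$. So the lowest components of $y_j^+[1]$ and $y^-_j[1]$ are
\[
\Res g_j^+(w)x_j^+(w)\otimes g_j^+(w)\,dw,\qquad\Res g_j^-(w)\otimes g_j^-(w)x_j^-(w)\,dw.
\]
By Lemma \ref{conj} these equal $J(y_j^+[1]\otimes1)J^{-1}$ and $J(1\otimes y_j^-[1])J^{-1}$. This gives \eqref{lead}.

We claim that \eqref{lead} determines the module structure. For $a=1,2$, let $\chi_a$ be the germ equal to $1$ on $\bigcup_k\omega^ke(\Pi_a)$ and to $0$ elsewhere. By Remark \ref{shift},
\[
X^\pm_{i,0}=X_i^\pm[\chi_1]+X_i^\pm[\chi_2],
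\]
where the first summand preserves the loop weight of $W$ and the second preserves that of $V$. By \eqref{lead}, therefore, $X_i^+[\chi_1]=X^+_{i,0}\otimes1$ and $X_i^-[\chi_2]=1\otimes X^-_{i,0}$. By \eqref{U3}, the commutator $[X_i^+[\chi_2],X_i^-[\chi_2]]$ depends only on $\Psi_i$. So the difference between the two versions of $X_i^+[\chi_2]$ commutes with $1\otimes X^-_{i,0}$. It has positive weight for $1\otimes K_i$, and hence vanishes by Lemma \ref{lef}. In the same way the two versions of $X_i^-[\chi_1]$ agree. Since the $X^\pm_{i,0}$ and $\Psi^\pm_i$ generate $U$, the claim follows.

Finally, let $n_1,n_2,n_3$ be the degrees of the factors in a triple product. By coassociativity, the $\Psi_i$ never raise $n_1$ and never lower $n_3$. So the description \eqref{RCR} remains valid, with blocks indexed by $n_3-n_1$ and with $C$ commuting with the $\Psi_i\otimes\Psi_i\otimes\Psi_i$. Thus an intertwiner is determined by its component preserving all three degrees. For the left-hand side of \eqref{cocycle}, the component preserving $n_3$ is $J_{V_1\otimes V_2,V_3}(F_{V_1,V_2}\otimes1)$. The component of this operator preserving $n_2$ is $J^{13}J^{23}J^{12}$. The right-hand side gives the same product.
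\end{proof}

By Lemma \ref{conj} and uniqueness, if a change of kernel replaces $J$ by $JZ$, it replaces $F$ by $FZ$.

To study the dependence on parameters, write the equation $FH'=H''F$, for $H\in U^0$, in components:
\begin{equation}\label{rec}
F_0=J,\qquad[H_0,F_n]=\sum_{0\le m<n}\big(F_mH'_{n-m}-H''_{n-m}F_m\big)\quad(n>0).
\end{equation}

\begin{lemma}\label{mero}
Let $V_1,\dots,V_n\in\Rep_\Pi Y$, with $\Pi$ admissible and a kernel fixed. For $1\le m<n$ and $s\in\C^n$ put
\[
V_s=V_1(s_1)\otimes\dots\otimes V_m(s_m),\qquad W_s=V_{m+1}(s_{m+1})\otimes\dots\otimes V_n(s_n).
\]
Then $F_{V_s,W_s}$ extends to a meromorphic function on a ball around $s=0$. It is holomorphic outside the hyperplanes $s_k=s_l$ with $k\le m<l$. Its determinant is holomorphic and invertible on the whole ball.
\end{lemma}
\begin{proof}
Write all residues as integrals over fixed small circles around the points of $\bigcup S(V_k)$. By Lemma \ref{fam}, $J$ and the matrices of the generators of $U$ on $M'$ and $M''$ are holomorphic for small $s$. The modules $V_s,W_s$ are in general position outside countably many hyperplanes. For small $s$ they are separated outside the hyperplanes listed in the lemma.

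At a separated point choose $H$ which separates. Then \eqref{rec} defines a meromorphic function on the ball, holomorphic near that point. It equals $F_{V_s,W_s}$ wherever the modules are in general position and $H$ separates. Any two such functions agree on a dense set, so they coincide. Finally, $\det F=\det J$.
\end{proof}

\section{Products of fundamental modules}

Fix a simple $Y$-module $L$ with fundamental highest loop weight. By a \emph{test module} we mean a product $L(a_1)\otimes\dots\otimes L(a_n)$, $n\geq0$.

\begin{proposition}\label{test}
Let $q$ be transcendental, let $\Pi$ be admissible, and let $V,W\in\Rep_\Pi Y$ be test modules. Then $F_{V(s),W}$ is holomorphic at $s=0$.
\end{proposition}
\begin{proof}
We may assume that neither module is trivial. Let $a_1,\dots,a_m$ be the parameters of $V$, and $a_{m+1},\dots,a_n$ those of $W$. For small $s\in\C^n$ put $L_k=L(a_k+s_k)$. Iterating $F$, we obtain a meromorphic family of intertwiners
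\[
F^{(n)}(s):GL_1\otimes\dots\otimes GL_n\longrightarrow G(L_1\otimes\dots\otimes L_n).
\]
Its determinant is holomorphic and invertible. The component of top degree is spanned by the product $v$ of the highest vectors. On it $F^{(n)}$ acts by a product $j(s)$ of eigenvalues of operators $J$, and $j(s)$ is also holomorphic and invertible.

By \eqref{G1} and \eqref{G2}, $GL_k=(GL)_{c_k}$ with $c_k=e(a_k+s_k)$, and $GL$ is a fundamental $U$-module. Consider a point $s^0$ at which $c_l/c_k\in E\cup E^{-1}$ for at most one pair $k<l$. Since $E\cap E^{-1}=\emptyset$, one of the two cases of (F5) applies to the source of $F^{(n)}$ at $s^0$.

In the first case there are $y_p\in U$ such that the vectors $y_pv$ form a basis of the source at $s^0$, and hence near $s^0$. Their images under $F^{(n)}$ are the vectors $j(s)y_pv$, computed in the target. These are holomorphic, so $F^{(n)}$ is holomorphic at $s^0$.

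In the second case let $v^*$ be the projection onto the top degree. The common kernel of the functionals $v^*\circ y$, $y\in U$, on the source at $s^0$ is a submodule not containing $v$. So it is zero, and some functionals $v^*\circ y_p$ form a basis of the dual space. Their compositions with $(F^{(n)})^{-1}$ are $j(s)^{-1}v^*\circ y_p$, computed in the target. Thus $(F^{(n)})^{-1}$ is holomorphic at $s^0$. Its determinant is invertible, so $F^{(n)}$ is holomorphic there too.

The points not considered form a set of codimension at least two. The polar set of a meromorphic function is a hypersurface, so $F^{(n)}$ has no poles. By \eqref{cocycle} for generic $s$,
\[
F_{V_s,W_s}=F^{(n)}\,\big(F^{(m)}\otimes F^{(n-m)}\big)^{-1},
\]
and the right-hand side is holomorphic near $0$. It remains to restrict to the line $s_1=\dots=s_m$, $s_{m+1}=\dots=s_n=0$.
\end{proof}

\section{Rational degeneration and cancellation of poles}

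We now remove the restrictions on the modules and on $q$.

\begin{theorem}\label{regular}
Let $\tau_0\in\C\setminus\Q$, let $\Pi$ be admissible for $\tau_0$, and let $V,W\in\Rep_\Pi Y$. Then, at $\tau=\tau_0$ and for any kernel on $S(V)-S(W)$, the function $F_{V(s),W}$ is holomorphic and invertible at $s=0$.
\end{theorem}
\begin{proof}
A change of kernel multiplies $F_{V(s),W}$ by a holomorphic invertible factor. So we may choose the kernel as we please. By Lemma \ref{mero}, only holomorphy has to be proved. We keep $Y$, $V$ and $W$ fixed and let $\tau$ vary.

\medskip
\emph{Step 1. Continuation in $\tau$.} Put $S=S(V)\cup S(W)$. The recursion of Lemma \ref{exist}, with zero initial values, produces a kernel on $S-S$ from the germs of the $\gamma_k$ on a finite set $T$ with $S-S\subset T\subset\Pi-\Pi$. The set
\[
\{\tau:\ r\tau x\in\Z\setminus\{0\}\text{ for some }x\in T\}
\]
is closed and discrete, and it contains neither $0$ nor $\tau_0$. Choose a bounded simply connected domain $B\ni0,\tau_0$ whose closure avoids it. Near $T\times B$ the $\gamma_k$ have branches which are holomorphic in $(x,\tau)$ and vanish at $\tau=0$. The resulting kernel $\varphi$ has the same two properties.

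Let $|s|<\varepsilon$ and $\tau\in B$, with $\varepsilon$ small. Then $J_{V(s),W}$ is holomorphic in $(s,\tau)$. By Lemma \ref{fam} and (F3), the matrices of the generators of $U$ on $M'$ and $M''$ are meromorphic, with poles only at rational $\tau$. The modules $V(s)$ and $W$ are in general position for a dense set of $(s,\tau)$, and they are separated whenever $s\neq0$ and $\tau\neq0$. The proof of Lemma \ref{mero} now shows that $F(s,\tau)=F_{V(s),W}$ is meromorphic in $(s,\tau)$, and holomorphic where $s\ne0$ and $\tau\notin\Q$.

So each irreducible component of the polar set is either the line $s=0$ or a line $\tau=\mathrm{const}\in\Q$. In particular
\begin{equation}\label{laurent}
F(s,\tau)=\sum_{k\ge-k_0}f_k(\tau)s^k,
\end{equation}
where the $f_k$ are meromorphic on $B$ and holomorphic at irrational $\tau$. It suffices to prove that $f_k=0$ near $\tau=0$ for all $k<0$. Near the origin, $F$ is a holomorphic function divided by a monomial in $s$ and $\tau$. Therefore it has an expansion in $\End(V\otimes W)\otimes\mathcal M((\tau))$, where $\mathcal M$ is the field of meromorphic germs at $s=0$. The $f_k$ with $k<0$ vanish if and only if all coefficients of this expansion are holomorphic at $s=0$.

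\medskip
\emph{Step 2. A universal series.} The Taylor series of $\gamma_k$ in $\tau$ lies in $\tau\C[x][[\tau]]$. A nonzero difference operator with constant coefficients is surjective on $\C[x]$. So the proof of Lemma \ref{exist} gives a solution $\widehat\varphi$ of \eqref{kernel} with entries in $\tau\C[x][[\tau]]$. Put
\[
\widehat J=\exp\sum_{i,j}(D_i\otimes D_j)[\widehat\varphi_{ij}(u+s-v)]\ \in\ (Y^0\otimes Y^0)[s][[\tau]].
\]

Let $H\in U^0$ be the coefficient of $z^{-r}$ in $-\sum_i\lambda_i\log(K_i^{-1}\Psi^+_i(z))$. By \eqref{G1} it acts as $\sum_i\lambda_iD_i[e^{tu}]$, where $t=2\pi\ii r\tau$. Expanding \eqref{G1} and \eqref{G2} in $\tau$, we see that each generator of $U$ acts by a series in $Y[[\tau]]$ which does not depend on the module. By (F2) and (F3), the expansions of $H'$ and $H''$ for the pair $V(s),W$ are therefore the images of two fixed elements of $(Y\otimes Y)[s]((\tau))$. Modulo $(Y\otimes Y)_+$, both elements equal
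\begin{align*}
H_0&=\sum_i\lambda_i\big(D_i[e^{t(u+s)}]\otimes1+1\otimes D_i[e^{tu}]\big)\\
&=-2t\,(\rho\otimes1+1\otimes\rho)+t^2\,(-2s\,\rho\otimes1+C)+O(t^3),
\end{align*}
where $C\in Y^0\otimes Y^0$ does not depend on $s$. On $Y_{-n}\otimes Y_n$ we get
\begin{equation}\label{ad}
\ad H_0=t^2\,(2ns+\ad C)+O(t^3).
\end{equation}
For $n>0$ this operator is invertible on $(Y_{-n}\otimes Y_n)((s^{-1}))((\tau))$. Hence \eqref{rec}, with $\widehat J$ in place of $J$, has a unique solution
\[
\widehat F_n\in(Y_{-n}\otimes Y_n)((s^{-1}))((\tau)),\qquad n\ge0 .
\]
These series do not depend on $V$ and $W$.

Formula \eqref{ad} also holds on the operators on $V\otimes W$ of bidegree $(-n,n)$. There $2ns+\ad C$ is invertible over $\C(s)$. So the same recursion has a unique triangular solution
\[
\widehat F_{V,W}\in\End(V\otimes W)\otimes\C(s)((\tau)).
\]
By uniqueness, its expansion at $s=\infty$ is the image of $\sum_n\widehat F_n$, and $\widehat F_{V(a),W}(s)=\widehat F_{V,W}(s+a)$ for all $a\in\C$.

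\medskip
\emph{Step 3. Comparison.} Put $Z=\widehat J^{-1}J$. It is a power series in $\tau$ with constant term $1$, and its coefficients are holomorphic at $s=0$. Each coefficient of $\varphi-\widehat\varphi$ solves \eqref{kernel} with zero right-hand side. By Lemma \ref{conj}, $Z$ commutes with $Y\otimes Y$, and hence with $H'$ and $H''$. So $\widehat F_{V,W}Z$ solves \eqref{rec} over $\mathcal M((\tau))$. By \eqref{ad} this solution is unique, and thus $F=\widehat F_{V,W}Z$. With Step 1 we obtain:

\smallskip
$(*)$ \emph{The $f_k$ with $k<0$ vanish if and only if the coefficients of $\widehat F_{V,W}$, which are rational functions of $s$, have no pole at $s=0$.}

\smallskip
This applies to any pair of $Y$-modules, since the set $S+\Z$ is admissible for all $\tau$ outside a countable set.

\medskip
\emph{Step 4. Conclusion.} First let $V,W$ be test modules. For $\tau$ outside a countable set, $q$ is transcendental and $S+\Z$ is admissible. By Proposition \ref{test}, the $f_k$ with $k<0$ vanish at all such $\tau$, and hence identically. By $(*)$, the coefficients of $\widehat F_{V,W}$ have no pole at $s=0$. Since $V(a)$ is again a test module, they have no pole at any $s=a$. So they are polynomials in $s$.

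It follows that, for all $l$ and all $k<0$, the coefficient of $\tau^ls^k$ in $\widehat F_n$ acts by zero on every product of two test modules. This coefficient is an element of $Y\otimes Y$. By Proposition \ref{sep} it is zero. Therefore
\[
\widehat F_n\in(Y\otimes Y)[s]((\tau)).
\]
Consequently the coefficients of $\widehat F_{V,W}$ are polynomials for \emph{all} $V$ and $W$. By $(*)$, the series \eqref{laurent} has no negative powers of $s$ for any $\tau\in B$, and in particular for $\tau=\tau_0$.
\end{proof}

\section{The tensor equivalence and its consequences}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a kernel on $\Pi-\Pi$. Using Theorem \ref{regular}, define $F_{V,W}$ as the value of $F_{V(s),W}$ at $s=0$. It is invertible. By Proposition \ref{generic} and continuity, it is $U$-linear and natural. If $V$ or $W$ is trivial, then $J=1$ and $F=1$.

To prove \eqref{cocycle}, we show that the function $F_{V_s,W_s}$ of Lemma \ref{mero} is holomorphic near $0\in\C^n$. Its poles can lie only on the hyperplanes $s_k=s_l$ with $k\le m<l$. Take a point of such a hyperplane outside countably many proper analytic subsets. At this point the set $\bigcup_p(S(V_p)+s_p+\Z)$ is admissible. Shifting $s_1,\dots,s_m$ by a common amount moves the point along a line transversal to the hyperplane. By Theorem \ref{regular}, the restriction of $F_{V_s,W_s}$ to this line has no pole at the point. So there is no pole along the hyperplane.

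Hence all four operators in \eqref{cocycle}, written for $V_1(s_1)$, $V_2(s_2)$, $V_3(s_3)$, are holomorphic near $s=0$, and their values at $0$ are the operators defined above. The identity holds for generic $s$ by Proposition \ref{generic}. It therefore holds at $s=0$.
\end{proof}

\begin{corollary}\label{indep}
Let $\sigma,\sigma'$ be automorphisms of the Dynkin diagram of $\g$, and let $q,q'\in\C^\times$ not be roots of unity. Then the tensor categories $\Rep U_q(L^\sigma\g)$ and $\Rep U_{q'}(L^{\sigma'}\g)$ are equivalent.
\end{corollary}
\begin{proof}
Let $p$ and $p'$ be the classes of $1/(r\tau)$ and $1/(r'\tau')$ in $\C/\Z$. Both have infinite order. A complete set for $(\tau,r)$ is the preimage of a set of representatives of $\C/\Z$ modulo $\Z p$.

Suppose that $p$ and $p'$ are linearly independent over $\Z$, and let $P$ be a set of representatives modulo $\Z p+\Z p'$. Then $P+\Z(p+p')$ is a set of representatives both modulo $\Z p$ and modulo $\Z p'$. Let $\Pi$ be its preimage. By Theorem \ref{main}, both categories are equivalent to $\Rep_\Pi Y$. In general, compare each of them with the category for a third parameter $\tau''$, chosen so that $p''$ is independent of $p$ and of $p'$.
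\end{proof}

\begin{remark}
The set $\Pi=\Z$ is admissible for all $q$ and $\sigma$. It gives equivalences between the subcategories with spectral parameters in $\bigcup_k\omega^kq^\Z$. They require no choice of representatives, and they match loop weights according to \eqref{G1}.
\end{remark}

\section{The twist for $\mathfrak{sl}(2)$}

Let $\g=\mathfrak{sl}(2)$. Let $L$ have the basis $v_+,v_-$, with
\[
x^+(u)=\frac{e_{12}}u,\qquad x^-(u)=\frac{e_{21}}u,\qquad\xi(u)v_\pm=\frac{u\pm2}u\,v_\pm .
\]
Take $V=L(s)$ and $W=L$, and put $z=e(s)$. Equation \eqref{kernel} reads
\[
\varphi(x+2)-\varphi(x-2)=\log\Gamma(1+\tau x).
\]
Divide $F_{V,W}$ by its eigenvalue on $v_+\otimes v_+$. The result fixes $v_+\otimes v_+$ and $v_-\otimes v_-$, and it acts on the other two vectors by
\[
v_-\otimes v_+\mapsto\beta\,v_-\otimes v_+,\qquad v_+\otimes v_-\mapsto\alpha\,v_+\otimes v_-+\kappa\,v_-\otimes v_+ .
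\]
Formula \eqref{J} gives $\alpha$ and $\beta$, and commutation with $X^+_0$ then gives $\kappa$:
\[
\alpha=\frac{\Gamma(1+\tau s)}{\Gamma(1+\tau s-2\tau)},\qquad
\beta=\frac{\Gamma(1+\tau s+2\tau)}{\Gamma(1+\tau s)},\qquad
\kappa=\frac{(q-q^{-1})z}{z-1}\,\beta-\frac2s\,\alpha .
\]
The first term of $\kappa$ comes from the trigonometric factor $R'$, and the second from the rational factor $R''$. Each has a pole at $s=0$. The two residues are
\[
\frac{\sin2\pi\tau}{\pi\tau}\,\Gamma(1+2\tau)\qquad\text{and}\qquad\frac2{\Gamma(1-2\tau)},
\]
and they are equal by the reflection formula. This is the simplest case of Theorem \ref{regular}.

\section{Appendix}

Here we prove three auxiliary statements used above. None of them depends on Sections 3--9.

\begin{lemma}\label{lef}
Let $M$ be a finite-dimensional module over $\mathfrak{sl}(2)$, or a type 1 module over $U_p(\mathfrak{sl}(2))$ with $p$ not a root of unity. An operator on $M$ of positive weight which commutes with the lowering generator is zero. The same is true for negative weight and the raising generator.
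\end{lemma}
\begin{proof}
In the classical case such an operator is a lowest weight vector of positive weight in the finite-dimensional module $\End M$. So it is zero. In the quantum case $M$ is a direct sum of strings with symmetric sets of weights. Hence the grading and the lowering generator extend to an action of $\mathfrak{sl}(2)$, and the classical case applies. The second assertion is symmetric.
\end{proof}

The idea that Serre relations are automatic on integrable modules is also used in \cite{GT2}.

\begin{proposition}\label{auto}
Suppose that operators on a finite-dimensional space $M$ satisfy the relations of $Y^0$ together with \eqref{Y1} and \eqref{Y2}. Then $M$ is a $Y$-module. The same holds for $U$ and the relations \eqref{U0}--\eqref{U2}, if the $K_i$ are diagonalizable with eigenvalues in $q^\Z$.
\end{proposition}
\begin{proof}
We treat $U$; the proof for $Y$ is the same, with $r=1$. Let $y$ be a noncommutative polynomial in the $X^+_{i,n}$ which vanishes in $U$. We may assume that it is homogeneous for the $K_i$, and we show by induction on its degree that it acts by zero on $M$. Degree zero is trivial.

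Using only \eqref{U0}--\eqref{U2}, write $[y,X^-_{j,0}]=\sum_ph_py_p$. Here the $h_p\in U^0$ are linearly independent, and the $y_p$ are polynomials of smaller degree in the $X^+$. By (F1), each $y_p$ vanishes in $U$, and hence on $M$ by induction. So $y$ commutes on $M$ with every $X^-_{j,0}$.

Let $\beta$ be the sum of the simple roots occurring in one monomial of $y$, and put $\bar\beta=\sum_k\sigma^k\beta$. Then $K_jyK_j^{-1}=q^{(\alpha_j,\bar\beta)}y$. Since $(\bar\beta,\bar\beta)>0$, the exponent is positive for some $j$. The operators $X^\pm_{j,0}$ and $K_j$ satisfy the relations of a quantum $\mathfrak{sl}(2)$, so Lemma \ref{lef} shows that $y$ acts by zero. Polynomials in the $X^-$ are treated in the same way.
\end{proof}

The last statement is known (see the appendix of \cite{GTW}). We include the short argument.

\begin{proposition}\label{sep}
An element of $Y$ which acts by zero on all test modules is zero. The same is true of an element of $Y\otimes Y$ which acts by zero on all products of two test modules.
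\end{proposition}
\begin{proof}
Let $y\neq0$ have degree $k$ in the filtration of (F1), with symbol $\bar y\in U(\g[u])$. It acts on $L(a_1)\otimes\dots\otimes L(a_n)$ by a polynomial in $a$ of degree at most $k$. The part of degree $k$ is the action of $\bar y$ on the product of the evaluation modules at $a_1,\dots,a_n$ built from the $\g$-module $L$.

The common kernel in $U(\g[u])$ of all these products is a bi-ideal. It contains no nonzero element of $\g[u]$, since $L$ is a faithful $\g$-module. A nonzero bi-ideal of an enveloping algebra contains a nonzero primitive element, so the common kernel is zero. This proves the first assertion, and the second follows by linear algebra.
\end{proof}

\end{document}
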